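\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lsa}{\lessapprox}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title{The optimal remainder in Weyl's law for H\"older continuous metrics}
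\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a compact manifold of dimension $n\geq3$, possibly with boundary, whose Riemannian metric is of class $C^\alpha$ for some $0<\alpha<1$. We show that the remainder in Weyl's law at frequency $\lambda$ is $O(\lambda^{n-\kappa+\epsilon})$, where $\kappa=\min\{1,6\alpha/(2\alpha+3)\}$. This holds for all $\alpha$ if $n\geq4$, and for $\alpha\geq1/2$ if $n=3$. The exponent known previously was $\kappa=\alpha$. We also construct, on every manifold, a $C^\alpha$ metric for which $\kappa$ cannot be increased. In particular, H\"ormander's estimate $O(\lambda^{n-1})$ fails by a power of $\lambda$ in the class $C^\alpha$ exactly when $\alpha<3/4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact smooth manifold of dimension $n\geq3$, whose boundary is smooth or empty. A Riemannian metric $g$, a positive weight $\rho$ and a boundary condition $\cW$ determine the eigenvalue problem
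\[
\Delta_{g,\cW}u=\Lambda\rho u ,
\]
where the Laplacian is non-negative. Let $N(\lambda)$ be the number of eigenvalues below $\lambda^2$, and write
\[
N(\lambda)=\frac{\omega_n}{(2\pi)^n}\,\lambda^n\int_M\rho^{n/2}\,d\mu_g+\cR(\lambda),
\]
with $\omega_n$ the volume of the unit ball. Weyl's law says that $\cR(\lambda)=o(\lambda^n)$. Building on work of Birman and Solomjak \cite{BS}, Bandara, Nursultanov and Rowlett \cite{BNR} proved it for rough metrics, which are only bounded and measurable. The first question that they leave open is to estimate $\cR(\lambda)$.

For a smooth metric on a closed manifold one has $\cR(\lambda)=O(\lambda^{n-1})$, see \cite{H68}, and the round sphere attains this order. It is natural to ask how the order of the remainder depends on the regularity between these two extremes. We answer this question on the H\"older scale. Put
\[
\kappa(\alpha)=\min\Big\{1,\ \frac{6\alpha}{2\alpha+3}\Big\},\qquad 0<\alpha<1 .
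\]

\begin{theorem}[Remainder estimate]\label{upper}
Let $g$ and $\rho>0$ be of class $C^\alpha$, and let $\cW$ be an admissible boundary condition. If $n\geq4$, or if $n=3$ and $\alpha\geq1/2$, then
\[
\cR(\lambda)=O\big(\lambda^{n-\kappa(\alpha)+\epsilon}\big)\qquad\text{for every }\epsilon>0 .
\]
If $n=3$ and $\alpha<1/2$, the same holds with $3\alpha/2$ in place of $\kappa(\alpha)$.
\end{theorem}

\begin{theorem}[Optimality]\label{lower}
For every $M$ and every $0<\alpha<1$ there is a $C^\alpha$ metric on $M$ such that, for $\rho=1$ and every admissible boundary condition,
\[
\limsup_{\lambda\to\infty}\frac{\log|\cR(\lambda)|}{\log\lambda}\geq n-\kappa(\alpha).
\]
\end{theorem}

\begin{corollary}[The critical regularity]
Let $n\geq3$. The estimate $\cR(\lambda)=O(\lambda^{n-1+\epsilon})$ holds for all $C^\alpha$ metrics on $M$ and all $\epsilon>0$ if and only if $\alpha\geq3/4$.
\end{corollary}

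\subsection{Remainder estimates for non-smooth coefficients}
For $C^\alpha$ coefficients, the best published estimate of which we are aware has the exponent $\alpha$ in place of $\kappa(\alpha)$. It is due to Zielinski \cite{Z98,Z04} and Ivrii \cite{I}; see also Miyazaki \cite{Miy}. The order $\lambda^{n-1}$ was reached by Zielinski for $C^{1,1}$ coefficients, by Ivrii for H\"older continuous first derivatives, and by Bronstein and Ivrii \cite{BI} for first derivatives with a logarithmic modulus of continuity. Mikkelsen \cite{Mik} gives a recent account. These works compare the operator with a mollified one. Mollification at the wavelength changes the coefficients by $\lambda^{-\alpha}$, which is where the exponent $\alpha$ comes from. In contrast, $\kappa(\alpha)>\alpha$ for all $0<\alpha<1$, and $\kappa(\alpha)\sim2\alpha$ as $\alpha\to0$.

Coefficients of low regularity can confine individual waves, as shown by Smith and Sogge \cite{SS} and by Castro and Zuazua \cite{CZ}. Theorem \ref{lower} requires much more. A proportion $\lambda^{-o(1)}$ of phase space has to be confined to short loops at once, and all these loops must resonate at one frequency.

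\subsection{Strategy and structure of the paper}
Take the wavelength as the unit of length. A waveguide of width $\theta^{-1}$ and depth $\theta^2$ holds a wave on a curve of radius $\theta^{-3}$. To capture most directions one needs $\theta^{-1}$ guides through each point. With random signs they add up to a perturbation of size $\theta^{3/2}$, and the H\"older condition permits this if $\theta^{3/2+\alpha}=\lambda^{-\alpha}$. Loops of length $\theta^{-3}$ then give a relative jump $\theta^3=\lambda^{-6\alpha/(2\alpha+3)}$ in $N$. We carry this out in \S\ref{sec:lower}. The guides follow a net of spheres, and their mutual scattering is cancelled by finitely many controls per guide and per oscillation. The ingredients are Gaussian beams \cite{Ra}, a control of jets in the spirit of Klingenberg and Takens \cite{KT}, and the probabilistic method.

Theorem \ref{upper} is proved in \S\ref{sec:upper}, after preparations in \S\ref{sec:setting} and \S\ref{sec:prelim}. Its core is an averaging lemma, which says that on average waves cannot turn faster than in this example. The classical model is the velocity averaging lemma of DiPerna and Lions \cite{DL}, with its gain of a quarter of a derivative. The exponent $3/4$ also occurs in the work of Champagnat and Jabin \cite{CJ} on rough forces, and Golse and M\"oller \cite{GM} have proved averaging lemmas for the Wigner equation. Our proof uses a multiplier of Morawetz type \cite{Mo} and a bootstrap. It bounds the commutator of the resolvent with the momentum; see \cite{FM,CL} for commutator bounds with smoother coefficients. An integration by parts in momentum, reminiscent of Luttinger's argument \cite{Lu}, turns this bound into the eigenvalue count. We end with some remarks in \S\ref{sec:remarks}.

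\section{The H\"older Riemannian manifold setting}\label{sec:setting}

A metric is of class $C^\alpha$ if it is positive definite and its coefficients in smooth charts are $\alpha$-H\"older up to the boundary. As in \cite{BNR}, an \emph{admissible boundary condition} is a closed subspace $\cW$ with $H^1_0(M)\subset\cW\subset H^1(M)$. The number $N(\lambda)$ is the largest dimension of a subspace of $\cW$ on which $\int(|\nabla u|_g^2-\lambda^2\rho|u|^2)\,d\mu_g$ is negative definite.

Lower bounds for the remainder come from clusters of eigenvalues.

\begin{lemma}\label{cluster}
Let $\rho=1$ and $0<\eta\leq1/2$. Let $u_1,\dots,u_J$ be unit vectors in the domain of $\Delta_{g,\cW}$ whose Gram matrix has norm at most $2$. If $\|(\Delta_{g,\cW}-\lambda^2)u_j\|\leq\eta\lambda^2/2$ for all $j$, then
\[
\max_\pm|\cR(\lambda\sqrt{1\pm\eta})|\geq J/8-C\eta\lambda^n .
\]
\end{lemma}

\begin{proof}
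The spectral projection $E$ onto $((1-\eta)\lambda^2,(1+\eta)\lambda^2)$ satisfies $3J/4\leq\sum\|Eu_j\|^2\leq2\rank E$. Over this interval the Weyl term increases by $O(\eta\lambda^n)$.
\end{proof}

\begin{example}[Beams on the sphere]\label{beams}
To the great circle of a unit sphere spanned by orthonormal vectors $e,e'$ we attach the spherical harmonic $(x\cdot(e+ie'))^\ell$. It has Gaussian decay at distance $\ell^{-1/2}$ from the circle. Harmonics attached to circles at distance $\ell^{-1/2+\gamma}$ or more are orthogonal up to $O(\ell^{-\infty})$. A tubular neighbourhood of a great circle of $S^n$ embeds isometrically in $M$ for a suitable smooth metric, and it carries $\gtrsim\ell^{(n-1)(1-2\gamma)}$ such beams. By Lemma \ref{cluster}, this proves Theorem \ref{lower} for $\alpha\geq3/4$.
\end{example}

\section{Analytic preliminaries}\label{sec:prelim}

\subsection{Notation}
Until the end of \S\ref{sec:upper}, $\gamma>0$ is small and fixed, and $L$ is large. We write $a\lesssim b$ if $a\leq Cb$, and $a\lsa b$ if $a\leq C(\log L)^Cb$, with $C$ independent of $L$. A quantity is \emph{negligible} if it is $O(L^{-N})$ for all $N$. We put $D=-i\partial$, $d=n-1$ and
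\[
\eps=L^{-\beta-\gamma},\qquad \beta=\max\Big\{\alpha,\ \frac12+\frac\alpha3,\ \frac{7-n}6\Big\}.
\]
Thus $\alpha/\beta$ is the exponent in Theorem \ref{upper}, and $\eps^2\leq L^{-1-2\gamma}$. For $1\leq r\lesssim L$ let
\[
\eps_r=\eps r^{\alpha-1}+L^{-1-\gamma},\qquad \mu_r=\min\{r^2/L,\ (r/L)^{1/2}\}.
\]
Checking the values $r=1$, $L^{1/3}$ and $L$, we find
\begin{equation}\label{numerology}
\eps_r\mu_r^{1/2}\lesssim L^{-1-\gamma},\qquad \eps_rr^{1/2}\lesssim L^{-1/2-\gamma},\qquad \eps_rr\lesssim L^{-\gamma}.
\end{equation}

\subsection{Periodic operators}
Functions and operators on $\R^n$ will be $L\Z^n$-periodic. We denote by $\Tr$ the trace per unit volume. It is $L^{-n}$ times the mean of the traces of the Bloch fibres. We put $\|A\|_2^2=\Tr A^*A$, and $\rank A$ is the trace of the projection onto the closure of the range. \emph{Small rank} means rank $\lsa1/L$.

We write $K\in\cJ$ if $K=K_1+K_2$, where $\|K_1\|_2^2\lsa L^{-1-\gamma}$ and $K_2$ has small rank. By Chebyshev's inequality, such a $K$ has norm at most $L^{-\gamma/2}$ up to an operator of small rank. For any decomposition $K=K_1+K_2$, projecting onto the range of $K_2$ gives
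\begin{equation}\label{HSrank}
\|K\|_2^2\leq\|K_1\|_2^2+\|K\|^2\rank K_2 .
\end{equation}

\subsection{Coefficients and forces}
A periodic function has a Littlewood--Paley decomposition $c=\bar c+\sum_rc_r$. Here $\bar c$ is the mean, $r$ is dyadic with $1\leq r\lesssim L$, and $c_r$ has frequencies $\approx1/r$, or $\gtrsim1$ if $r=1$. We call $c$ a \emph{force} if $\|c_r\|_\infty\lsa\eps_r$ and $|\bar c|\lsa L^{-1-\gamma}$. We call $u$ a \emph{coefficient} if $\|u\|_\infty\lesssim1$ and its $C^\alpha$ seminorm is $\lesssim\eps$.

\begin{lemma}\label{product}
If $u$ is a coefficient and $c$ is a force, then $uc$ and $\la w\ra^{-1}(u(\cdot+w)-u)$ are forces.
\end{lemma}

\begin{proof}
We have $\|u_r\|_\infty\lesssim\eps r^\alpha$, which gives the second claim. For the first, write $uc=\sum u_{\gg r}c_r+\sum u_rc_{\gtrsim r}+\bar u\bar c$, where the subscripts indicate sums over scales that include the mean. The terms of the first sum have the frequencies and size required. Those of the second are $\lsa r\eps_r^2\lesssim L^{-1-\gamma}$.
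\end{proof}

Let $T_wu=u(\cdot+w)$. For $A=\int A_w(X)T_w\,dw$ we write $A=O(s)$ if $|A_w|\lsa s\la w\ra^{-N}$ for all $N$. A \emph{cutoff} is a Fourier multiplier with a fixed $C_c^\infty$ symbol. We call $A$ \emph{localised} if $A=\Pi A\Pi$ for some cutoff $\Pi$. A \emph{force operator} is a localised $A$ such that $\la w\ra^NA_w$ is a force, uniformly in $w$, for each $N$. Force operators are $O(\eps)$.

Let $V$ be a vector of coefficients. Consider sums and finite products of operators $\int u_w(X)T_w\,d\nu(w)$, where the measure $\nu$ decays rapidly and the $u_w$ are smooth functions of $V$, possibly translated or mollified. When $V$ is a constant $v$, such an expression is a Fourier multiplier $a(v,\zeta)$, which we call its \emph{frozen symbol}. Move all coefficients to the left and evaluate them at $X$. Lemma \ref{product} then gives the following rule.
\begin{equation}\label{freeze}
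\text{\emph{A localised expression with frozen symbol zero is a force operator.}}
\end{equation}
By the same lemma, force operators are stable under adjoints and under products with localised expressions. If $a(v,\zeta)$ is smooth and compactly supported in $\zeta$, we put $a^\sharp=\Pi\Op(a(V(X),\zeta))$. Here $\Op$ is the left quantisation and the cutoff $\Pi$ equals $1$ near the support of $a$.

\subsection{Quoted results}\label{sec:quoted}
Besides the standard pseudodifferential calculus we use the following.

\emph{The local Weyl law} \cite[\S17.5]{H3}. Let $\rho^{-1}D\cdot aD$ be uniformly elliptic on a domain containing the unit ball, with coefficients in a bounded subset of $C^\infty$ on that ball. For $\lambda\geq1$, its spectral function at the centre and at energy $\lambda^2$ differs from the Weyl density by $O(\lambda^{n-1})$. By finite propagation speed, the bound is independent of the operator and the boundary conditions outside the ball.

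\emph{The local lemma} \cite{AS}. Suppose that each of finitely many events has probability at most $p$ and is independent of the collection of all but $m$ of the others. If $ep(m+1)\leq1$, then with positive probability none of them occurs.

\emph{Gaussian concentration} \cite{Le}. If $\omega$ is a standard Gaussian vector and $|\nabla F|\leq1$, then $\mathbf P(|F(\omega)-\mathbf EF|>s)\leq2e^{-s^2/2}$.

\section{Proof of the remainder estimate}\label{sec:upper}

\subsection{The statement of the periodic problem}
Let $V=(V^{ij},V^0)$ be real and periodic, with $V^{ij}=V^{ji}$, $\|V\|_\infty\lesssim L^{-\gamma}$ and $C^\alpha$ seminorm $\lesssim\eps$. Put
\[
P_V=|D|^2-1+U_V,\qquad U_V=\sum D_iV^{ij}D_j-V^0 .
\]
Let $\mathsf w(v)$ be $(2\pi)^{-n}$ times the volume of $\{\zeta:|\zeta|^2+\sum v^{ij}\zeta_i\zeta_j<1+v^0\}$.

\begin{theorem}\label{periodic}
We have $\big|\Tr1_{(-\infty,0)}(P_V)-\overline{\mathsf w(V)}\big|\lsa1/L$.
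\end{theorem}

We first regularise the operator. Let $\hat\phi$ be an even bump function, equal to $1$ for $|q|\leq10$ and to $0$ for $|q|\geq20$. Let $\Pi_0$ be an even cutoff equal to $1$ for $|\zeta|\leq30$. Set
\[
P=|D|^2-1+\Pi_0U_{\phi*V}\Pi_0 ,
\]
and let $p(v,\zeta)$ be the frozen symbol of $P$.

Let $u$ be a normalised Bloch eigenfunction of $P_s=(1-s)P_V+sP$ with eigenvalue in $[-1,1]$. Let $J$ be a smooth multiplier equal to $0$ for $|\zeta|\leq3$ and to $1$ for $|\zeta|\geq4$. By ellipticity,
\begin{equation}\label{high}
\|Ju\|_{H^1}\lesssim\|[P_s,J]u\|_{H^{-1}}\lesssim\eps .
\end{equation}
The form $U_{V-\phi*V}$ is $O(\eps)$ on $H^1$, and it vanishes when both arguments have frequencies $\leq4$. The form $U_{\phi*V}-\Pi_0U_{\phi*V}\Pi_0$ vanishes when one of them does. Hence the eigenvalue has derivative $\la(P-P_V)u,u\ra=O(\eps^2)$ in $s$. It therefore suffices to prove Theorem \ref{periodic} for $P$, together with the estimate
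\begin{equation}\label{window}
\Tr1_{[-\eta,\eta]}(P)\lsa\eta,\qquad 1/L\leq\eta\leq1 .
\end{equation}

\subsection{An auxiliary problem: averaging for one-way waves}
Choose $\xi_0<1$ and finitely many rational orthonormal frames with the following property. For any two unit covectors there is a frame, with coordinates $X=(t,x)$ and $\zeta=(\tau,\xi)$ in $\R\times\R^d$, in which both have $|\xi|<\xi_0$. In each frame our functions are periodic in every coordinate, with period a fixed multiple of $L$.

Fix a frame. For $|\xi|\leq\xi_0$ and small $v$, the zeros of $p$ are $\tau=a(v,\xi)$ and $\tau=-a(v,-\xi)$, where $a(0,\xi)=(1-|\xi|^2)^{1/2}$. Extend $a$ to all $\xi$ so that $a_0=a(0,\cdot)$ is even, has uniformly negative Hessian and has bounded derivatives of order $\geq2$, and so that $a-a_0$ is compactly supported in $\xi$. Let $b(t)$ be the Weyl quantisation in $x$ of $\phi*(a(V,\xi)-a_0(\xi))$. Define
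\[
H_+(t)=a_0(D_x)+b(t),\qquad H_-=-H_+^{\mathsf T},\qquad Q_\sigma=D_t-H_\sigma(t),\quad\sigma=\pm .
\]
The unitary propagator of $H_\sigma$ conjugates $Q_\sigma$ to $D_t$. So if $e_t:L^2(\R^n)\to L^2(\R^d)$ denotes evaluation at time $t$, then
\begin{equation}\label{evaluation}
\|e_t\,\varphi(Q_\sigma)\|\lesssim\|\varphi\|_{L^2(\R)} .
\end{equation}

A \emph{path} is a periodic family $f(t)$ of periodic operators on $L^2(\R^d)$. Let $\la f,g\ra$ be the mean over $t$ of the trace per unit volume of $g^*f$, and let $\|f\|$ be the corresponding norm. Put $\|f\|_*=\|f\|+\sup_t\|f(t)\|_{\rm op}$. The notation $O(s)$ applies to paths, with $w\in\R^d$. A \emph{force path} is defined like a force operator, with $w\in\R^d$ and cutoffs in $D_x$.

Each path is assigned a type $(\sigma,\sigma')$. It is \emph{parallel} if $\varpi=\sigma\sigma'$ equals $1$, and \emph{opposite} otherwise. We put
\[
\cL f=Q_\sigma f-fQ_{\sigma'},\qquad [f]=\sup_{s>0}s^{-1/2}\|e^{is\cL}f-f\| .
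\]
The group $e^{is\cL}$ preserves both norms and respects products. Thus, if $f,g$ have the same type and $\|f\|_*,\|g\|_*\lesssim1$, then $gf^*$ and $f^*g$ are parallel and
\begin{equation}\label{algebra}
\|gf^*\|_*+\|f^*g\|_*\lesssim1,\qquad [gf^*]+[f^*g]\lesssim[f]+[g].
\end{equation}
Let $f_s=\varphi(s\cL)f$, where $\varphi\in C_c^\infty$ equals $1$ near $0$. Let $\psi\neq0$ be a real even bump function supported away from $0$. Then $\|f_s\|_*\lesssim\|f\|_*$ and $[f_s]\lesssim[f]$, and the spectral theorem gives
\begin{equation}\label{besov}
\|f-f_s\|+s\|\cL f_s\|\lesssim s^{1/2}[f],\qquad [f]\approx\sup_ss^{-1/2}\|\psi(s\cL)f\| .
\end{equation}

We localise paths by means of the operators
\[
kf=D_xf-\varpi fD_x,\qquad yf=xf-fx .
\]
They commute in the parallel case, and $[k_i,y_j]=-2i\delta_{ij}$ in the opposite case. Let $\cM(\delta,Y)$ consist of the Weyl quantisations of symbols $m_0(\delta k,y/Y)$, where $m_0$ ranges over a bounded subset of $C_c^\infty((\R^d\setminus0)\times\R^d)$. Constants may depend on this subset. Each $m\in\cM(\delta,Y)$ is an integrable superposition of left and right multiplications by unitaries, so it is bounded for $\|\cdot\|$ and for $\|\cdot\|_*$. Put
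\[
\ell=L^{\gamma/10},\qquad Y_\delta=1/\mu_\delta,\qquad \Gamma_\delta=\mu_\delta/\delta\gtrsim1/L .
\]
We call $(\delta,Y)$ \emph{admissible} if $1\leq\delta\lesssim L$ and $\ell\leq Y\lesssim\ell Y_\delta$, and if moreover $Y\geq\ell\delta$ in the opposite case. The calculus of $\cM(\delta,Y)$ then has Planck constant at most $1/\ell$. We write $\tilde m$ for an element of the class that equals $1$ near the support of $m$.

\begin{prop}\label{averaging}
If $(\delta,Y)$ is admissible, $m\in\cM(\delta,Y)$ and $\|f\|_*\lesssim1$, then
\begin{equation}\label{avg}
(\delta Y)^{-1}\|mf\|^2+[mf]^2\lesssim\ell^3\big([f]^2+\Gamma_\delta\big).
\end{equation}
\end{prop}

\begin{proof}
For $G\geq1$ put $\mathsf N(f)^2=[f]^2+G\Gamma_\delta$. Let $\mathsf H(G)$ be the assertion that the left side of \eqref{avg} is $\lesssim\ell^3\mathsf N(f)^2$ for all types and all $\delta,Y,m,f$ as above. By Step 1 below, $[\cL,m]$ is bounded, so $\mathsf H(L)$ is true. We assume $\mathsf H(G)$ and show that the left side is in fact $\lsa\ell^2\mathsf N(f)^2$. This implies $\mathsf H(G\ell^{-1/2})$, and about $20/\gamma$ repetitions complete the proof. Negligible errors are absorbed by $\Gamma_\delta$ and will be omitted.

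Replacing $b$ by its transpose if necessary, we have $\cL=D_t-\sigma(\cL_0+\cV)$. Here $\cL_0f=a_0(D_x)f-\varpi fa_0(D_x)$, while $\cV f$ equals $bf-fb$ in the parallel case and $bf+fb^{\mathsf T}$ in the opposite case.

\emph{Step 1: the free part.} Take the Fourier transform of the kernel $f(x,x')$ in $(x+x')/2$, with dual variable $q$. Then $\cL_0=a_0(D_y+q/2)-\varpi a_0(D_y-q/2)$, and $k$ equals $q$ in the parallel case and $2D_y$ in the opposite case. Let $u$ be minus the gradient of the symbol of $\cL_0$ with respect to $D_y$. In both cases $u=Ak$, where $A$ is an average of $-\nabla^2a_0$. For each $q$, the calculus in $y$ shows that $[\cL_0,m]$ has principal symbol $iu\cdot\nabla_ym$, and that each further term gains a factor $1/\ell$. In particular
\begin{equation}\label{free}
\|[\cL_0,m]f\|\lesssim(\delta Y)^{-1}\|\tilde mf\| .
\end{equation}

\emph{Step 2: the rough part.} We claim that, for $\|f\|_*,\|g\|_*\lesssim1$,
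\begin{equation}\label{rough}
|\la[m,\cV]f,g\ra|\lesssim\mathsf N(f)\mathsf N(g).
\end{equation}
Let $F=O(1)$ be a path with $x$-frequencies $\approx1/r$, and let $h$ be parallel with $\|h\|_*\lesssim1$. Some multiplier in $\cM(r,\ell)$ reproduces $F$, so $\mathsf H(G)$ gives
\begin{equation}\label{pairing}
|\la F,h\ra|\lsa\ell^2\big(r^{1/2}[h]+(G\mu_r)^{1/2}\big).
\end{equation}

Write $b(t)$ as a superposition of the operators $E_{q,w}=e^{i(q\cdot x+w\cdot D_x)}$. The amplitude decays rapidly in $w$, so we may assume $|w|\leq\ell$. The part of $\cV$ belonging to $E_{q,w}$ is
\[
\cV_{q,w}f=E_{q,w}f-\varpi fE_{q,\varpi w}=E_{q,w}\cdot(1-\varpi Z)f,\qquad Z=e^{-i(q\cdot y+w\cdot k)} .
\]
Put $m^+(k,y)=m(k+q,y-w)$, so that $m(E_{q,w}f)=E_{q,w}\cdot m^+f$. In the opposite case the compositions $Z\circ m$ and $m^+\circ Z$ have Weyl symbols $Zm^+$ and $Zm$. Therefore, in both cases,
\begin{equation}\label{double}
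[m,\cV_{q,w}]f=E_{q,w}\cdot m_{q,w}f,\qquad\text{where $m_{q,w}$ has the symbol }(m^+-m)(1-Z).
\end{equation}
If $|q|\delta\ll1$, the two factors are $O(|q|\delta+|w|/Y)$ and $O(|q|Y+|w|/\delta)$.

Decompose $b=b_>+\sum_{r\leq\delta Y}b_r$ dyadically in $x$. Then $b_r=O(\eps r^\alpha)$, and $b_>=O(L^{-\gamma})$ has frequencies $\lesssim1/(\delta Y)$. We treat $b_r$ as follows.
\begin{enumerate}
\item If $r\lesssim\min(\delta,Y)$, we keep the terms of the commutator separate.
\item If $\delta\ll r\lesssim Y$, we commute $m$ with the left and the right multiplication separately. The difference $m^+-m$ and its analogue on the right gain $\delta/r$.
\item If $Y\ll r\lesssim\delta$, the type is parallel. We treat $\la\cV mf,g\ra$ and $\la f,\cV m^*g\ra$ separately. The factor $1-Z$ gains $Y/r$.
\item If $r\gg\max(\delta,Y)$, we use \eqref{double}, which gains $\delta Y/r^2$.
\end{enumerate}
In the last three cases the multiplier, divided by the gain, lies in $\cM(\delta,Y)$. It depends smoothly on $(rq,w)$, with bounds polynomial in $w$. Cut the $w$-integral into unit pieces and expand the multiplier in a Fourier series in $(rq,w)$. The exponentials only translate and modulate the kernel of $b_r$. Hence the contribution of $b_r$ is a convergent combination of terms $\la F\cdot m'f,g\ra$ and $\la m'f\cdot F,g\ra$, and of such terms with $f$ and $g$ exchanged. Here $m'\in\cM(\delta,Y)$, $F$ is as in \eqref{pairing}, and the total weight is $\lesssim\ell c(r)$, where
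\[
c(r)=\eps r^\alpha\min(1,\delta/r)\min(1,Y_\delta/r).
\]
Each term is a pairing of $F$ with a product such as $h=g(m'f)^*$. By \eqref{algebra} and $\mathsf H(G)$ we have $[h]\lesssim\ell^{3/2}(\mathsf N(f)+\mathsf N(g))$.

Let $r_1\leq r_2$ be the two numbers $\delta$ and $Y_\delta$. Then $r_1^2r_2=L$ and $\Gamma_\delta=r_1/L$. Since $c(r)\leq r_1\eps_r$, \eqref{numerology} gives $c(r)\mu_r^{1/2}\lesssim L^{-\gamma}\Gamma_\delta$. The function $c(r)r^{1/2}\Gamma_\delta^{-1/2}$ is largest at $r_1$ or at $r_2$, where it equals $\eps L^{1/2}r_1^\alpha$ and $\eps L^{3/4}r_2^{\alpha-3/4}$. Both are $\lesssim L^{-\gamma}$, because $r_1\leq L^{1/3}\leq r_2\lesssim L$. By \eqref{pairing}, the $b_r$ together contribute $\lsa L^{-\gamma}\ell^5\mathsf N(f)\mathsf N(g)$.

For $b_>$ we use \eqref{double}, which gains $(\delta Y)^{-1}$. Multiplication by $E_{q,w}$ now preserves the localisation in $(k,y)$. So the contribution is $\lsa L^{-\gamma}(\delta Y)^{-1}\|\tilde mf\|\|\tilde mg\|\lesssim L^{-\gamma}\ell^3\mathsf N(f)\mathsf N(g)$. This proves \eqref{rough}.

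\emph{Step 3: the first term of \eqref{avg}.} We show that
\begin{equation}\label{mass}
(\delta Y)^{-1}\|mf\|^2\lsa\ell^2\mathsf N(f)^2 .
\end{equation}
By \eqref{besov} we may replace $f$ by $f_1$. We may also assume that $m$ is supported where $k$ lies in a narrow cone about a unit vector $e$. On a slightly larger cone, $u\cdot e\gtrsim|u|\approx|k|$. Consider the symbol
\[
m_*=\chi_1(\delta k)^2\,\Phi\Big(\frac{e\cdot y}{\varrho}\Big)\,\chi_2\Big(\frac y{C\ell Y_\delta}\Big)^2,\qquad\varrho=(C^2Y^2+|y|^2)^{1/2}.
\]
The bump functions $\chi_1,\chi_2$ give factors equal to $1$ near the support of $m$, and $\chi_1$ is supported in the larger cone, away from $0$. The derivative $\Phi'$ is the square of a bump function which is positive at $0$ and has small support, and $C$ is large. On the support of $\Phi'$,
\[
u\cdot\nabla_y\frac{e\cdot y}\varrho=\frac1\varrho\Big(u\cdot e-\frac{u\cdot y}\varrho\,\frac{e\cdot y}\varrho\Big)\gtrsim\frac1{\delta\varrho}.
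\]
A dyadic partition in $\varrho$ writes $m_*$ as a sum of $O(\log L)$ multipliers in admissible classes $\cM(\delta,Y')$. It also writes $u\cdot\nabla_ym_*$ as a sum of squares of symbols of size $(\delta Y')^{-1/2}$, plus a term $O(\Gamma_\delta)$ from the derivative of $\chi_2$. The first square is elliptic on the support of $m$. By Step 1 and $\mathsf H(G)$, the lower order terms contribute $\lsa\ell^{-1}\ell^3\mathsf N(f)^2$. Thus
\[
(\delta Y)^{-1}\|mf\|^2\lsa|\la[\cL_0,m_*]f,f\ra|+\ell^2\mathsf N(f)^2 .
\]
By \eqref{rough}, we may replace $\cL_0$ by $\cL$. The $\cL$-spectrum of $f$ is bounded. Decomposing it dyadically down to $1/L$ and using \eqref{besov}, we get
\[
|\la[\cL,m_*]f,f\ra|\leq2|\la\cL f,m_*f\ra|\lsa[f][m_*f]+1/L\lsa\ell^{3/2}\mathsf N(f)^2 .
\]
This proves \eqref{mass}.

\emph{Step 4: the second term.} Let $h=mf$ and $g=\tilde\psi(s\cL)h$, where $\tilde\psi(z)=\psi(z)^2/z$. Then
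\[
s^{-1}\|\psi(s\cL)h\|^2=s^{-1}\la m(f-f_s),\psi(s\cL)^2h\ra+\la m\cL f_s,g\ra+\la[\cL,m]f_s,g\ra .
\]
The first two terms are $\lesssim[f][h]$ by \eqref{besov}. We have $\|g\|\lesssim\|mf\|$, $\|g\|_*\lesssim1$ and $[g]\lesssim[h]$. So by \eqref{free}, \eqref{mass} and \eqref{rough}, the last term is $\lsa\ell^2\mathsf N(f)^2+\mathsf N(f)\mathsf N(h)$. Since $[h]\lesssim[f]+1$ may be assumed finite, taking the supremum over $s$ gives $[h]^2\lsa\ell^2\mathsf N(f)^2$.
\end{proof}

\begin{prop}\label{forcepath}
For a force path $F$ and a path $f$ of any type,
\[
|\la F,f\ra|\lesssim L^{-3\gamma/4}\big(L^{-1/2}[f]+L^{-1}\|f\|_*\big).
\]
\end{prop}

\begin{proof}
Let $\|f\|_*=1$. Suppose first that $f$ is opposite. Then $k$ multiplies the Weyl symbol of $F$ by $2\xi$. Decompose $F$ dyadically into pieces with $|k|\approx1/\delta$, $1\leq\delta\leq L^{1/3}$, and a rest of norm $\lsa\eps L^{-d/6}$. The piece at scale $\delta$ has norm $\lsa\eps\delta^{-d/2}$ and is reproduced by a multiplier in $\cM(\delta,\ell\delta)$. By Proposition \ref{averaging},
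\[
|\la F,f\ra|\lsa\eps L^{-d/6}+\ell^2\eps\sum_\delta\delta^{1-d/2}\big([f]+(\delta/L)^{1/2}\big)\lsa\ell^2\eps\big([f]+L^{-1/2}+L^{-d/6}\big).
\]
This suffices, because $\beta\geq1/2$ and $\beta\geq1-d/6$.

Now let $f$ be parallel. By \eqref{pairing} with $G=1$ and \eqref{numerology}, the bound holds for a sum over dyadic $r$ of paths $O(\eps_r)$ with $x$-frequencies $\approx1/r$, plus a path $O(L^{-1-\gamma})$. Call such a sum \emph{good}. The dyadic decomposition in $(t,x)$ writes $F$ as a good path plus $\sum_\delta D_tA_\delta$. Here $A_\delta=O(\delta\eps_\delta)$ has $x$-frequencies $\lesssim1/\delta$, and $D_tA_\delta=O(\eps_\delta)$. For $A=A_\delta$ we have
\[
\la D_tA,f\ra=\la D_tA,f-f_\delta\ra+\la A,\cL f_\delta\ra+\la[H_\sigma,A],f_\delta\ra .
\]
The first two terms are $\lsa\eps_\delta\delta^{1/2}[f]$, which suffices by \eqref{numerology}.

It remains to see that $[H_\sigma,A]$ is good. The $x$-dyadic pieces of $A$ and of $b$ are $O(r\eps_r)$, so $[a_0(D_x),A]$ is good. The commutator of two paths with $x$-frequencies $\lesssim1/r$ gains a factor $1/r$, and the $x$-means of two paths commute. Hence $[b_r,A_{\gg r}]$ and $[b_{\gg r},A_r]$ are $O(\eps_r)$ with frequencies $\approx1/r$, while $[b_r,A_{\approx r}]=O(r\eps_r^2)=O(L^{-1-\gamma})$.
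\end{proof}

\subsection{Comparison of the one-way and the second order problems}
Let $R$ range over $P$, the identity $I$, and the operators $Q_\pm$ of all frames. Put
\[
\Omega_P=\R^n,\qquad\Omega_I=\{|\zeta|\neq1\},\qquad\Omega_{Q_\sigma}=\{\sigma\tau>0,\ |\xi|<\xi_0\}.
\]
On compact subsets of $\Omega_R$, and for small $v$, the frozen symbol of $R$ is a smooth non-vanishing multiple of $p$. For $1/L\leq\eta\leq1$ let $W_R=\min\{1,|R-i\eta|\}^{1/2}$. Applying the adjoint of \eqref{evaluation} to the columns of a kernel, we see that
\begin{equation}\label{HS}
\|W_R^{-1}A\|_2\lsa s\qquad\text{if }A=O(s)\text{ and }R\neq P .
\end{equation}

\begin{lemma}\label{sameframe}
Let $F$ be a force operator and let $R,R'\in\{I,Q_+,Q_-\}$ belong to one frame. Then $W_R^{-1}FW_{R'}^{-1}\in\cJ$.
\end{lemma}

\begin{proof}
By \eqref{HS} we may assume that $R=Q_\sigma$ and $R'=Q_{\sigma'}$. For the same reason we may replace $W_R^{-1}$ by $w(R)=1_{[-1,1]}(R)W_R^{-1}$, and likewise for $R'$.

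Let $c(X,\tau,\xi)$ be the left symbol of $F$, and let $\tau-a'(v,\xi)$ be the frozen symbol of $R'$. Divide:
\[
c=c_0+c_1\cdot(\tau-a'(V,\xi)),\qquad c_0(X,\xi)=c\big(X,a'(V(X),\xi),\xi\big).
\]
The identity $e^{is\tau}-e^{isa'}=i(\tau-a')\int_0^se^{is'\tau+i(s-s')a'}ds'$ shows that $\Op(c_1)=O(\eps)$. Since $c$ has bounded $X$-spectrum and freezing $V$ costs a factor $\eps$, a large cutoff in $D_x$ on the left changes $\Op(c_0)$ by $O(\eps^2)$. The result is a force path $F_0$, by Lemma \ref{product}. Thus $F=F_0+O(\eps)R'+O(\eps^2)$. By \eqref{HS}, the last two terms contribute operators with $\|\cdot\|_2\lsa\eps+\eps^2\eta^{-1/2}\lesssim\eps$. It remains to treat $K=w(R)F_0w(R')$, which has finite Hilbert--Schmidt norm.

For a periodic operator $T$ we have $\Tr(T^*K)=\la F_0,f\ra$, where $f(t)=e_tw(R)\,T\,(e_tw(R'))^*$. By \eqref{evaluation}, $\|f(t)\|_{\rm op}\lsa\|T\|$. Split both functions $w$ into $O(\log L)$ pieces, on which $|z|+\eta\approx s$ and $|z|+\eta\approx s'$ respectively. Apply Bernstein's inequality in the time variable that has the smaller bandwidth. It shows that the corresponding part of $f$ has squared norm $\lesssim\|T\|_2^2/\max(s,s')$. Its $\cL$-spectrum lies within $O(\max(s,s'))$ of the origin. Hence $[f]\lsa\|T\|_2$ and $\|f\|\lsa L^{1/2}\|T\|_2$. Proposition \ref{forcepath} gives
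\[
|\Tr(T^*K)|\lesssim L^{-\gamma/2}\big(L^{-1/2}\|T\|_2+L^{-1}\|T\|\big).
\]
Let $K_2$ be the part of $K$ with singular values above $CL^{-\gamma/2}$, with $C$ large. Taking for $T$ its polar partial isometry, we get $\rank K_2\leq1/L$. Taking $T=K-K_2$, we get $\|K-K_2\|_2^2\lesssim L^{-1-\gamma}$.
\end{proof}

\begin{prop}\label{compare}
The following hold for $1/L\leq\eta\leq1$ and all $R,R'$.
\begin{enumerate}
\item[(i)] If the cutoff $\chi$ is supported in $\Omega_R\cap\Omega_{R'}$, then $W_R\chi W_{R'}^{-1}$ has norm $\lsa1$ up to small rank.
\item[(ii)] If $F$ is a force operator, then $W_R^{-1}FW_R^{-1}\in\cJ$.
\end{enumerate}
\end{prop}

\begin{proof}
First, (i) implies (ii) for the same $\eta$. Only the case $R=P$ is new. Write $F$ as a finite sum of terms $\chi F\chi'$, with real cutoffs of small support. By the choice of the frames, we can arrange that these are supported in $\Omega_S$ and $\Omega_{S'}$, for a pair $S,S'$ covered by Lemma \ref{sameframe}. Then
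\[
W_P^{-1}\chi F\chi'W_P^{-1}=(W_S\chi W_P^{-1})^*(W_S^{-1}FW_{S'}^{-1})(W_{S'}\chi'W_P^{-1})\in\cJ .
\]

Statement (i) is trivial for $\eta=1$. We assume (i) and (ii) for $\eta$ and deduce (i) for $\eta L^{-\gamma/2}\leq\eta'\leq\eta$. Finitely many such steps prove the proposition.

By \eqref{freeze}, $R\chi=BR'+F$, where $F$ is a force operator and $B$ has the form $a^\sharp$. We may choose a real cutoff $\chi_1$ supported in $\Omega_R\cap\Omega_{R'}$ with $\chi_1B=B$ and $\chi\chi_1=\chi$. Then $F=\chi_1F+(1-\chi_1)F\chi_1$. Therefore
\[
K:=W_R^{-1}FW_{R'}^{-1}=(W_{R'}\chi_1W_R^{-1})^*\,W_{R'}^{-1}FW_{R'}^{-1}+W_R^{-1}(1-\chi_1)FW_R^{-1}\,(W_R\chi_1W_{R'}^{-1})
\]
lies in $\cJ$, and so has norm at most $L^{-\gamma/2}$ up to small rank. From now on we form the weights with $\eta'$. Then $K$ has norm at most $1$ up to small rank.

For dyadic $s$ let $E_s=1_{(s/2,s]}(W_{R'}^2)$ and $E_s'=1_{(4s,\infty)}(W_R^2)$. Clearly $(1-E_s')W_R\chi W_{R'}^{-1}E_s$ has norm $\lesssim1$. If both projections are non-zero, then $|R'|\leq s$ on the range of $E_s$, and $|R|\gtrsim W_R^2$ on the range of $E'_s$. Hence
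\[
E_s'W_R\chi W_{R'}^{-1}E_s=E_s'W_R^2R^{-1}\big(E_s'W_R^{-1}BR'W_{R'}^{-1}E_s+KE_s\big)
\]
has norm $\lesssim1$ up to small rank. Summing over the $O(\log L)$ values of $s$ gives (i).
\end{proof}

\subsection{The density of states}
\begin{proof}[Proof of Theorem \ref{periodic}]
Let $E=1_{[-\eta,\eta]}(P)$. Let $\chi=\Pi\chi$ be a cutoff supported in $\Omega_R$, $R\neq P$. Then $\chi E=(\Pi W_R^{-1})(W_R\chi W_P^{-1})W_PE$. So \eqref{HS}, Proposition \ref{compare}(i) and \eqref{HSrank} give $\|\chi E\|_2^2\lsa\eta$. Together with \eqref{high}, this proves \eqref{window}.

Now let $G=(P-i\eta)^{-1}$. Let $\partial_jA=i[A,X_j]$, which differentiates symbols in $\zeta_j$, and put $B_j=\partial_jP$. Let $\mathcal C$ be the class of sums of an operator $a^\sharp$ and a localised operator $O(\eps)$. It is stable under $\partial_j$. For $A\in\mathcal C$ or $A=B_j$, we claim that
\begin{equation}\label{commutator}
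\|[A,G^k]\|_2\lsa L^{-1/2}\eta^{-k}.
\end{equation}
It suffices to take $k=1$, and the claim is trivial for $A=O(\eps)$. For $A=a^\sharp$ or $B_j$, the commutator $[P,A]$ is a force operator by \eqref{freeze}. Since $\|\eta^{1/2}W_PG\|\leq1$, Proposition \ref{compare}(ii) shows that $\eta[A,G]=\eta G[P,A]G$ lies in $\cJ$. It has norm $\lesssim1$, so \eqref{HSrank} gives the claim.

For $A\in\mathcal C$ we have $\Tr\partial_j(AG^{k-1})=0$, that is,
\[
\Tr\big((\partial_jA)G^{k-1}\big)=\sum_{m=1}^{k-1}\Tr(AG^mB_jG^{k-m}).
\]
If $S$ and $T$ commute, then
\[
\Tr(ASBT)+\Tr(ATBS)=\Tr\big((AB+BA)ST\big)+\Tr\big([A,S][B,T]\big).
\]
The last term is quadratic in the commutators. Hence \eqref{commutator} yields
\begin{equation}\label{parts}
\Big|\frac{k-1}2\Tr\big((AB_j+B_jA)G^k\big)-\Tr\big((\partial_jA)G^{k-1}\big)\Big|\lsa L^{-1}\eta^{-k}.
\end{equation}
If $A=O(\eps)$, then by \eqref{commutator} we may replace $AB_j+B_jA$ by $2AB_j$ here.

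Since $|\nabla_\zeta p|+|p|\gtrsim1$, every symbol can be written as $a=\sum a_j\partial_{\zeta_j}p+a'(p-i\eta)$. Thus
\[
a^\sharp=\tfrac12\sum(a_j^\sharp B_j+B_ja_j^\sharp)+a'^\sharp(P-i\eta)+O(\eps).
\]
If $A=A\Pi=O(\eps)$, we decompose the symbol of $\Pi$ in this way and obtain $A=\sum Aa_j^\sharp B_j+Aa'^\sharp(P-i\eta)+O(\eps^2)$. All remainders are localised. So for $k\geq2$ and $A\in\mathcal C$, \eqref{parts} shows that $\Tr(AG^k)=\Tr(A'G^{k-1})$ for some $A'\in\mathcal C$, up to an error $\lsa L^{-1}\eta^{-k}$. By induction, $|\Tr(AG^k)|\lsa\eta^{-1}+L^{-1}\eta^{-k}$. For $k>n/2$ and a large cutoff $\Pi$, \eqref{high} gives $|\Tr((1-\Pi)G^k)|\lesssim1+\eps^2\eta^{-k}$. We conclude that
\begin{equation}\label{traceG}
\eta^k|\Tr G^k|\lsa\eta^{k-1}+1/L .
\end{equation}

Put $\Phi(s)=\frac12+\frac1\pi\int_0^s\operatorname{Im}(1+iu)^{-k}\,du/u$. Then $\Phi(s)-1_{(-\infty,0)}(s)=O(\la s\ra^{-k})$, and $|\eta\partial_\eta\Tr\Phi(P/\eta)|\leq\eta^k|\Tr G^k|$. Let $\eta_0=L^{-\gamma/C}$ with $C=C(n)$ large, and choose $k$ so large that $\eta_0^{k-1}\leq1/L$. Use \eqref{window} to compare the sharp count with $\Tr\Phi(LP)$, and integrate \eqref{traceG} from $1/L$ to $\eta_0$. This gives
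\[
\big|\Tr1_{(-\infty,0)}(P)-\Tr\varphi(P)\big|\lsa1/L,
\]
where $\varphi$ is the product of $\Phi(\cdot/\eta_0)$ with a fixed bump function equal to $1$ on $[-2,2]$.

It remains to compute $\Tr\varphi(P)$. For bounded non-real $z$ let $G_0=\Op((p(V,\zeta)-z)^{-1})$. Then $G_0(P-z)=1+F$, so
\[
(P-z)^{-1}=G_0-FG_0+F^2(P-z)^{-1}.
\]
The symbol of $F$ is compactly supported in $\zeta$. By Lemma \ref{product}, the kernels of $F$ and $FG_0$ are forces, up to a fixed power of $|\operatorname{Im}z|^{-1}$. Up to such a power, $\Tr(FG_0)$ is therefore the mean of a force, and $\|F\|_2^2\lsa\eps^2$. The Helffer--Sj\"ostrand formula gives
\[
\Big|\Tr\varphi(P)-(2\pi)^{-n}\int\overline{\varphi(p(V,\zeta))}\,d\zeta\Big|\lsa L^{-1-\gamma}\eta_0^{-C}=1/L,
\]
where the bar is the mean in $X$. Finally, the preceding paragraph applies to each constant $V=v$. It shows that $(2\pi)^{-n}\int\varphi(p(v,\zeta))\,d\zeta$ differs from $\mathsf w(v)$ by $\lsa1/L$.
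\end{proof}

\subsection{The remainder on a H\"older Riemannian manifold}
\begin{lemma}\label{cube}
Let $S$ be a parallelepiped of bounded eccentricity and diameter $L/10$. Let $V$ be defined on $S$, vanish at some point, and have $C^\alpha$ seminorm $\lesssim\eps$. With either Dirichlet or Neumann conditions, $P_V$ has $\int_S\mathsf w(V)+O(L^{n-1+\gamma})$ negative eigenvalues on $S$.
\end{lemma}

\begin{proof}
Take the Whitney extension of $V$, cut it off at scale $L$, and regard it as a function on the torus $T=\R^n/L\Z^n$. It satisfies the hypotheses of Theorem \ref{periodic}, and $|\partial^\nu V|\lesssim\dist(X,S)^{-|\nu|}$ outside $S$. Let $H=(1+V^0)^{-1}\sum D_i(\delta^{ij}+V^{ij})D_j$. For $\Omega=S$ or $T\setminus S$, let $N_D(\Omega,E)$ and $N_N(\Omega,E)$ count its Dirichlet and Neumann eigenvalues below $E$. On $T\setminus S$ we allow any Bloch condition. Throughout, $|E-1|\leq1/L$.

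Choose an even Schwartz function $\varphi$ that decreases on $[0,\infty)$, with $\varphi'(1)<0$ and $\hat\varphi$ supported in $[-\frac12,\frac12]$. Let $\Sigma$ be the part of $\Omega$ within distance $1$ of $\partial S$. By finite propagation speed, $\varphi(\sqrt H)1_\Sigma$ does not change if we replace $\Omega$ by a layer of bounded width. By bracketing, this layer has $O(L^{n-1}s^n)$ eigenvalues below $s^2$, for $s\geq1$. This has two consequences.

First, $\varphi(\sqrt H)1_\Sigma$ has squared Hilbert--Schmidt norm $O(L^{n-1})$. So the integral of the spectral function over $\Sigma$ is $O(L^{n-1})$. On the rest of $T\setminus S$ the rescaled local Weyl law holds with error $O(1/\dist(X,S))$. Hence both counts on $T\setminus S$ equal the Weyl term up to $O(L^{n-1}\log L)$. We bracket on $T$, average over the Bloch conditions and use Theorem \ref{periodic}. It follows that, up to $O(L^{n-1+\gamma})$, the number $N_D(S,E)$ is at most the Weyl term and $N_N(S,E)$ is at least the Weyl term.

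Second, on $S$ the operator $\varphi(\sqrt{H_N})-\varphi(\sqrt{H_D})$ vanishes on functions supported outside $\Sigma$. Taking $s=L^{\gamma/n}$, we see that it is negligible up to an operator of ordinary rank $O(L^{n-1+\gamma})$. By the min-max principle, $N_N(S,E)\leq N_D(S,E+1/L)+O(L^{n-1+\gamma})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
As in \cite{BNR}, triangulate $M$ smoothly. For any admissible $\cW$, the number $N(\lambda)$ lies between the sums of the Dirichlet and of the Neumann counts of the simplices. So we consider a form $\int(a\nabla u\cdot\nabla\bar u-\lambda^2\varrho|u|^2)$ with $C^\alpha$ coefficients on a Euclidean simplex $\Omega$.

Let $L_0=\lambda^{\alpha/(\beta+\gamma)}$. Among the dyadic cubes in $\Omega$ with side between $c/\lambda$ and $L_0/\lambda$, select the maximal ones. There are $O((\lambda/L_0)^n)$ of the largest size, and $O(s^{1-n})$ of each smaller side $s$. The rest of $\Omega$ consists of $O(\lambda^{n-1})$ convex cells of diameter $O(c/\lambda)$. If $c$ is small, each cell has Neumann count at most one, by Poincar\'e's inequality for convex sets.

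On a cube of side $s$, make a linear change of variables that normalises the coefficients at the centre. The form becomes a multiple of that of $P_V$, with $L\approx\lambda s\lesssim L_0$, and the seminorm of $V$ is $\lesssim\lambda^{-\alpha}\lesssim L^{-\beta-\gamma}$. Lemma \ref{cube} applies; for bounded $L$ its conclusion is trivial. Bracketing gives
\[
|\cR(\lambda)|\lesssim\lambda^nL_0^{\gamma-1}+\lambda^{n-1+\gamma}.
\]
Since $\gamma>0$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of optimality}\label{sec:lower}

The notation of \S\ref{sec:upper} is no longer in force. The building block is the following.

\begin{prop}\label{block}
There is a constant $C=C(n)$ with the following property. For each small $\gamma>0$ and all sufficiently small $\theta>0$, there are $r\in[\theta^{-3},\theta^{-3-C\gamma}]$ and a smooth metric $g$ on $\R^n$, Euclidean outside the ball $B(0,2r)$, such that
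\[
|g-I|+\theta^{-1}|\nabla g|\leq\theta^{3/2-C\gamma}.
\]
Moreover, $C_c^\infty(B(0,2r))$ contains at least $\theta^{C\gamma}r^{n-1}$ unit vectors, with Gram matrix of norm at most $2$, which satisfy $\|(\Delta_g-1)u\|\leq\theta^{7/2-C\gamma}$.
\end{prop}

Implicit constants may now depend on $\gamma$ but not on $\theta$. We write $A\prec B$ if $|A|\lesssim\theta^{-C\gamma}B$, with $C$ depending only on $n$. Put
\[
\hbar=\theta^\gamma,\qquad w=\frac1{\theta\hbar},\qquad R=\frac w\theta,\qquad\vartheta=\hbar^8,\qquad r\approx\frac R{\theta\vartheta},\qquad K\approx\hbar^{-3},
\]
where $r/R$ and $2\pi r/(RK)$ are integers. The guides will have width $w$, and a ray will oscillate in a guide with period $2\pi R$.

\subsection{A net of spheres}
Write $x=(x',z)\in\R^2\times\R^{n-2}$, and put
\[
t=r\arg x',\qquad y=\frac{|x|^2-r^2}{2|x'|},\qquad\tau=t/R .
\]
A dot denotes $\partial_\tau$. In the region $|y|,|z|\lesssim\vartheta r$ we use $(t,y,z)$ as coordinates. There the Euclidean metric is $dt^2+dy^2+dz^2+O(\vartheta)$, its coefficients are smooth at scale $r$, and $\partial_t$ is orthogonal to $\partial_y$ and $\partial_z$. For $c\in\R^2$ with $|c|\leq\vartheta r$, the sphere $\Sigma_c$ with centre $(c,0)$ and radius $r_c=(r^2+|c|^2)^{1/2}$ has the equation
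\[
y=c\cdot e(t/r),\qquad e(\varphi)=(\cos\varphi,\sin\varphi).
\]
This equation does not involve $z$, so the spheres cross each other in the same pattern at every height. We displace them slightly to make all crossings transversal.

\begin{lemma}\label{web}
There are $\approx\vartheta^2\hbar K^{-3}r$ centres $c$, and periodic functions $d_c(\tau)$ with $|\partial_\tau^jd_c|\lesssim K^{2-j}$ for all $j$, with the following property. Put
\[
Y_c=w^{-1}c\cdot e(t/r)+d_c,\qquad Y_{cl}=Y_c-Y_l,\qquad E_{cl}=1_{\{|Y_{cl}|\leq3\}}\,|\dot Y_{cl}|^{-1}.
\]
Then, for all $\tau$ and $c$, we have $E_{cl}\leq\hbar^2$ for $l\neq c$, and $\sum_{l\neq c}E_{cl}\leq\hbar$.
\end{lemma}

\begin{proof}
Choose the centres independently and uniformly in the disc. At each time, the undisplaced points $(Y_c,\dot Y_c)$ have expected density $\lesssim K^{-3}$ in the plane. By Chernoff's bound and a net of polynomial size, we can fix the centres so that, at all times, each box with sides $K^2$ and $u\geq K$ contains $O(|\log\theta|+u/K)$ of these points.

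Let $d_c=K^2\sum_m(\xi_{cm}+\xi'_{cm}(\tau/K-m))\chi(\tau/K-m)$. Here and below $\chi$ is a bump function, supported in the open unit ball and equal to $1$ on the ball of radius $1/2$. The $\xi_{cm},\xi'_{cm}$ are independent and uniform in $[-1,1]$. At each time, $(d_c/K^2,\dot d_c/K)$ has a bounded density.

Consider the event that $|Y_{cl}|\leq3$ and $|\dot Y_{cl}|\leq\hbar^{-2}$ at some $\tau\in[mK,(m+1)K]$. Since $\ddot Y_{cl}=O(1)$, these inequalities then hold, with larger constants, at a point of a grid of mesh $\hbar^2$. So the event has probability
\[
\lesssim K\hbar^{-2}\cdot K^{-2}\cdot\hbar^{-2}K^{-1}\approx\hbar^2 .
\]
It is possible only if the two undisplaced points lie in a common box with sides $O(K^2)$ and $O(K)$ at time $mK$. Each possible event therefore shares variables with $O(|\log\theta|)$ others. By the local lemma we can avoid them all, so that $E_{cl}\leq\hbar^2$. A dyadic summation in $|\dot Y_{cl}|$ gives $\sum_lE_{cl}\lesssim|\log\theta|(\hbar^2+K^{-1})$.
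\end{proof}

We have $|\dot Y_{cl}|\lesssim\vartheta/\theta$, and hence
\begin{equation}\label{thetaE}
\theta\lesssim\vartheta E_{cl}\qquad\text{wherever }|Y_{cl}|\leq3 .
\end{equation}
In particular, at most $1/\theta$ of the strips $|y/w-Y_c|\leq1$ contain any one point.

\subsection{The metric}
Choose $\nu\in C_c^\infty((0,2\pi);\R^{n-2})$ whose components equal $e^{s_j\tau}$ on some interval, with rationally independent real numbers $s_j$. Extend it periodically. For $X\in\R$ and $\zeta\in\R^{n-2}$ put $X_0=\nu(\tau)\cdot\zeta$ and
\[
S^0=\tfrac i2(X-X_0)^2+\dot X_0(X-X_0),\qquad U^0=\tfrac12(X-X_0)^2-\ddot X_0(X-X_0)+\tfrac12\dot X_0^2 .
\]
Then $S^0_\tau+\frac12(S^0_X)^2+U^0=0$, and $S^0=iX^2/2$ for $\tau\in2\pi\Z$.

Let $N=\lceil1000/\gamma\rceil$. Let $\mathcal P$ be the real vector space of complex polynomials of degree $\leq N$ in $(X,Z,\zeta)\in\R\times\R^{n-2}\times\R^{n-2}$, modulo the imaginary polynomials that do not involve $X$. A \emph{control} is a real polynomial $a(\tau,X,Z)$ of degree $\leq N$ in $(X,Z)$, with coefficients in $C_c^\infty(0,2\pi)$. If we add $a$ to $U^0$ and keep $S(0)$ fixed, the linearised change of $S(2\pi)$ is
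\begin{equation}\label{control}
-\int_0^{2\pi}a\big(\tau,Xe^{i\tau}+\nu(\tau)\cdot\zeta,Z\big)\,d\tau .
\end{equation}
The functions $e^{ij\tau}\nu^\beta$, where $j\in\Z$ and $\beta$ is a multi-index, are linearly independent. So finitely many moments of a real test function against those with $j\geq0$ can be prescribed freely, provided that the moments with $j=0$ are real. It follows that \eqref{control} maps the controls onto $\mathcal P$. Fix a space $\mathcal A$ of controls on which it is an isomorphism.

For each $c$ and each interval $I_m=[2\pi m,2\pi(m+1)]$ we shall choose $a_{cm}\in\mathcal A$ with $|a_{cm}|\leq1$. Let $a_c$ equal the translate of $a_{cm}$ on $I_m$, and put
\[
H_c(\tau,X,Z,\zeta)=\chi(Z)\,\partial_X\Big(\chi(X)\int_0^X\big(U^0-\ddot d_cX'+a_c\big)\,dX'\Big).
\]
This function has integral zero in $X$, and it is a polynomial of degree two in $\zeta$. So
\[
h_c(k,k)=2\theta^2k_t^2\,H_c\Big(\tau,\ \frac yw-Y_c(\tau),\ \frac z{\vartheta r},\ \frac{k_z}{\vartheta k_t}\Big)
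\]
is a quadratic form in the covector $k=(k_t,k_y,k_z)$. Let $\varsigma$ be smooth and odd, with $\varsigma=1$ on $[1,\infty)$. For real parameters $\omega=(\omega_c)$ define
\[
g^{-1}=I+h,\qquad h=\sum_c\varsigma(\omega_c)h_c,\qquad h^{(c)}=h_c+\varsigma(\omega_c)\sum_{l\neq c}\varsigma(\omega_l)h_l .
\]
We shall tune the guide $c$ to the perturbation $h^{(c)}$. This equals $h$ when $\omega_c\geq1$, and it is unchanged when $\omega$ is replaced by $-\omega$.

\subsection{An auxiliary problem along a great circle}
Fix $c$. Let $s=|x-(c,0)|-r_c$, and let $(\tilde t,\tilde z)$ be the coordinates $(t,z)$ of the radial projection of $x$ to $\Sigma_c$. For $p=(Z,\zeta)$ with $|p|\leq1/10$, let $\Gamma_p=\{\tilde z=z_p(\tilde t)\}$ be the great circle of $\Sigma_c$ with $z_p(0)=\vartheta rZ$ and $z_p'(0)=\vartheta\zeta$. Let $u_0$ be its harmonic of degree $\ell=\lfloor r_c\rfloor$, as in Example \ref{beams}, travelling towards increasing $t$ and constant along radii. Put
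\[
k=-i\,\frac{du_0}{u_0},\quad v=(k\cdot\nabla\tilde t)|_{s=0},\quad V=h^{(c)}(k,k),\quad B=h^{(c)}(k,dt),\quad V_c=\frac{\ell(\ell+n-2)}{(r_c+s)^2}-1 .
\]
The subscript $0$ on $v,V,B$ means restriction to $\tilde z=z_p(\tilde t)$, where these functions are real. Let $b_1,b_2,b_3,b_4$ be the values on $\Gamma_p$ of $|\nabla\tilde t|^2$, $\partial_t\tilde t$, $\partial_ts$ and $\partial_s(y-c\cdot e(t/r))$. We consider the equation
\begin{equation}\label{reduced}
2iv_0\partial_{\tilde t}\Psi=-\partial_s^2\Psi+(V_c+V_0+Q)\Psi-ib_3\big(2B_0\partial_s+(\partial_sB_0)\big)\Psi
\end{equation}
for $\Psi(\tilde t,s)$, where $f=-V_0/(2v_0)$ and $Q=b_1f^2+2b_2B_0f$. It conserves $\int|\Psi|^2ds$.

In this subsection we put $\tau=\tilde t/R$, $X_c=d_c/b_4$ and $X=s/w-X_c$. Let $\dot\varphi=\frac12\dot d_c^2+c_0$, where the constant $c_0=O(\hbar)$ makes $e^{i\varphi/\hbar}$ periodic. The substitution
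\begin{equation}\label{ansatz}
\Psi=\exp\big(i(v_0\dot X_cX+\varphi+S)/\hbar\big)
\end{equation}
turns \eqref{reduced} into
\begin{equation}\label{HJ}
v_0S_\tau+\tfrac12S_X^2+AS_X-\tfrac{i\hbar}2(S_{XX}+A_X)+U=0,
\end{equation}
where $A=b_3B_0/\theta$ and
\[
U=\frac{V_c+V_0+Q}{2\theta^2}+Av_0\dot X_c+v_0\partial_\tau(v_0\dot X_c)X-\tfrac12v_0^2\dot X_c^2+v_0\dot\varphi .
\]
A \emph{jet solution} is a polynomial $S$ of degree $\leq N$ in $(X,p)$, with coefficients depending on $\tau$, for which the left side of \eqref{HJ} vanishes to order $N$ at $(X,p)=0$. This is a finite system of ordinary differential equations.

\begin{lemma}\label{tuning}
For each $m$ there are controls $a_{cm}(\omega)=O(\hbar)$ with the following properties. For every $c$, the jet solution on $I_m$ that starts at $iX^2/2$ ends at $iX^2/2$ in $\mathcal P$. It equals $iX^2/2+O(\hbar)$ for $|X|\leq1$ and $|p|\leq\hbar$. The map $\omega\mapsto(a_{cm})_c$ is even and $C^1$, and its derivative has norm $\lesssim1$ from $\ell^2$ to $\ell^2$.
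\end{lemma}

\begin{proof}
All bounds below hold for $|X|\leq1$, together with any fixed number of derivatives in $X$, $p$ and the controls.

We have $v_0,b_4,k_t=1+O(\vartheta)$. Along $\Gamma_p$ and on $I_m$, the pair $(z/(\vartheta r),k_z/(\vartheta k_t))$ equals $p_m+O(\vartheta)$, where $p_m$ is $p$ rotated by the angle $2\pi mR/r$. Also $s=O(wK^2)$, $t-\tilde t=O(s)$ and $\vartheta K^2\leq\hbar$. It follows that $V_c/\theta^2=O(\hbar)$, and that
\begin{equation}\label{argument}
y/w-Y_l(t/R)=Y_{cl}(\tau)+X+O(\hbar),
\end{equation}
where the error also has bounded $\tau$-derivatives. Suppose for a moment that the other guides are absent. The term $-\ddot d_cX$ in $H_c$ cancels the acceleration term in $U$, so that $A=O(\hbar)$ and $U=(U^0+a_c)(\tau,X,p_m)+O(\hbar)$.

Now consider a guide $l\neq c$. By \eqref{thetaE}, it contributes $O(E_{cl})$ to each of $A$, $A\dot X_c$, $f/\theta$ and $B_0/\theta$. In particular $Q/\theta^2$ is a quadratic expression in sums of size $O(\hbar)$. By \eqref{argument}, the guide contributes to $V_0/(2\theta^2v_0)$ a term $G_l(\tau,Y_{cl}(\tau),X,p)$. The function $G_l(\tau,u,X,p)$ has bounded derivatives, is supported in $|u|<3$, and has integral zero in $u$. Put
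\begin{equation}\label{Theta}
\Theta_0=\sum_{l\neq c}\frac1{\dot Y_{cl}}\int_{-\infty}^{Y_{cl}}G_l\,du .
\end{equation}
The $l$-th term is $O(E_{cl})$. Since $\ddot Y_{cl}=O(1)$, its $\tau$-derivative is $G_l+O(E_{cl})$. Therefore $S+\Theta_0$ solves an $O(\hbar)$ perturbation of the jet system for
\[
S_\tau+\tfrac12S_X^2+U^0+a_c=0,
\]
and the derivative of this perturbation with respect to $(a_{lm},\omega_l)$ is $O(E_{cl}(\tau))$.

Let $\mathcal F_c\in\mathcal P$ be the class of $S-iX^2/2$ at the end of $I_m$, written in the variables $(X,p_m)$. Let $\mathcal F^0(a_{cm})$ be the same quantity for the unperturbed system. Then $\mathcal F^0(0)=0$, and the derivative of $\mathcal F^0$ at $0$ is the isomorphism \eqref{control}. By Gronwall's inequality, $\mathcal F_c$ is defined when all controls lie in a fixed small ball. There $\mathcal F_c-\mathcal F^0(a_{cm})$ and its derivative in $(a_{cm},\omega_c)$ are $O(\hbar)$. Its derivative in $(a_{lm},\omega_l)$ is bounded by a constant times
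\[
\int_{I_m}E_{cl}\,d\tau+\sum_{\tau\in\partial I_m}E_{cl}(\tau).
\]
This matrix is symmetric, with row sums $O(\hbar)$. Hence it has norm $O(\hbar)$ on $\ell^\infty$ and on $\ell^2$. The contraction principle in $\ell^\infty$ gives a unique small solution of the equations $\mathcal F_c=0$, and this solution is $O(\hbar)$. Implicit differentiation gives the bound in $\ell^2$. The equations are even in $\omega$, and so is the solution. Finally $S=S^0+O(\hbar)$, and $X_0=O(\hbar)$ for $|p|\leq\hbar$.
\end{proof}

We use these controls, and let $\omega$ be a standard Gaussian vector. The value of $h$ at a point is an odd function of $\omega$, so it has mean zero. At most $1/\theta$ guides contribute to it, each with a term $\prec\theta^2$. By Lemma \ref{tuning}, its gradient in $\omega$ has length $\prec\theta^{3/2}$. The same argument applies to derivatives of $h$. By Gaussian concentration and a net of polynomial size, we can fix $\omega$ such that
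\begin{equation}\label{hbound}
\partial_{t,y}^\beta\partial_z^{\beta'}h\prec\theta^{3/2+|\beta|}r^{-|\beta'|},\qquad|\beta|+|\beta'|\leq4,
\end{equation}
and such that $\omega_c\geq1$ for at least a tenth of the centres. This gives the bound on $g$ in Proposition \ref{block}. For $s\prec\theta^{-1}$, the bounds \eqref{hbound} also hold in the coordinates $(\tilde t,s,\tilde z)$.

\subsection{The quasimodes}
\begin{proof}[Proof of Proposition \ref{block}]
Let $\omega_c\geq1$ and $|p|\leq\hbar$. On $I_m$, insert the jet solution into \eqref{ansatz} and multiply by $\chi(X)$. The result has modulus $\approx e^{-X^2/2\hbar}$ for $|X|\leq1/2$, and it is $O(\theta^\infty)$ for $|X|\geq\hbar^{1/3}$. By the choice of $N$, it solves \eqref{reduced} up to $O(\theta^{100})$, together with its derivatives of order $\leq4$.

At the end of $I_m$ we have $S=iX^2/2+i\sigma_m(p)$ with $\sigma_m$ real. Conservation of the norm forces $\sigma_m(p)=O(\theta^{50})$. Adding a constant to $S$ does not affect \eqref{HJ}, so the pieces join smoothly. After a full turn the function has been multiplied by $1+O(\theta^{40})$, which we remove by a smooth factor. We obtain a periodic function $\Psi$ that solves \eqref{reduced} up to $O(\theta^{30})$.

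We have $\partial_s^j\Psi\prec\theta^j$ for $j\leq4$. Equation \eqref{reduced} and its derivative, together with \eqref{hbound}, give
\begin{equation}\label{Psit}
\partial_{\tilde t}\Psi-if\Psi\prec\theta^2,\qquad\partial_{\tilde t}^2\Psi-(i\partial_{\tilde t}f-f^2)\Psi\prec\theta^{7/2}.
\end{equation}

We work in the tube $|X|\leq1$, $|\tilde z-z_p|\leq\sqrt r/\hbar$. There $|\tilde z-z_p|/r\prec\theta^{3/2}$ and $s/r\prec\theta^2$. Define $\Theta(\tilde t,s,\tilde z)$ as in \eqref{Theta}, using $V/(2\theta^2v)$ in place of its restriction. Then $V/(2v)-\partial_{\tilde t}\Theta/\hbar\prec\theta^2$. Both this difference and $\Theta$ are smooth in $\tilde z$ at scale $r$. Since $k$ is tangent to $\Gamma_p$, we obtain
\begin{equation}\label{corrector}
\Theta-\Theta_0\prec\theta^{3/2},\qquad\frac2\hbar\,k\cdot\nabla(\Theta-\Theta_0)-(V+2vf)\prec\theta^{7/2}.
\end{equation}
Put
\[
\tilde\Psi=\Psi\exp\Big(-\frac{b_1f+b_2B_0}{2v_0}-\frac{i(\Theta-\Theta_0)}\hbar\Big),\qquad
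u_{c,p}=\chi\Big(\frac{\hbar(\tilde z-z_p)}{\sqrt r}\Big)\Big(1+\frac s{r_c}\Big)^{\frac{1-n}2}u_0\,\tilde\Psi .
\]
The cutoff causes an error $O(\theta^\infty)$.

By \eqref{hbound}, $\Delta_g$ is unitarily equivalent, through multiplication by $(\det g)^{1/4}$, to $D\cdot(I+h)D$ plus a potential $\prec\theta^{7/2}$. Apply $D\cdot(I+h)D-1$ to $u_{c,p}$ in polar coordinates about $c$, and discard terms $\prec\theta^{7/2}$. These include $h\nabla^2\tilde\Psi$, $\nabla h\nabla\tilde\Psi$, $h/r$, $(s/r)\,k\cdot\nabla\tilde\Psi$, and every term with a $\tilde z$-derivative except $k\cdot\nabla\tilde\Psi$. In terms of size $\prec\theta^2$ we may restrict the coefficients to $\tilde z=z_p$. What remains is the prefactor of $\tilde\Psi$ in $u_{c,p}$, multiplied by
\[
\Big(-\partial_s^2-2ik\cdot\nabla-b_1\partial_{\tilde t}^2+V_c+V-ib_2\big(2B_0\partial_{\tilde t}+(\partial_{\tilde t}B_0)\big)-ib_3\big(2B_0\partial_s+(\partial_sB_0)\big)\Big)\tilde\Psi .
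\]
By \eqref{reduced} and \eqref{Psit}, this operator applied to $\Psi$ gives, to the same accuracy,
\[
\big(V+2vf-i\partial_{\tilde t}(b_1f+b_2B_0)+b_1f^2+2b_2B_0f-Q\big)\Psi .
\]
The last three terms cancel by the definition of $Q$. The exponential in $\tilde\Psi$ contributes only through $-2ik\cdot\nabla$. Its first term cancels $-i\partial_{\tilde t}(b_1f+b_2B_0)$, and by \eqref{corrector} its second term cancels $V+2vf$. The volume of the tube is $\prec\|u_{c,p}\|^2$. After normalisation we therefore have quasimodes with error $\prec\theta^{7/2}$.

Let $p$ run through a maximal subset of $\{|p|\leq\hbar\}$ in which the points $\vartheta p$ are $(\hbar\sqrt r)^{-1}$-separated. This gives at least $\theta^{C\gamma}r^{n-2}$ functions for each of at least $\theta^{C\gamma}r$ centres. We claim that distinct functions have inner product $O(\theta^\infty)$, which will complete the proof.

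For equal centres, integrate first in $\tilde z$. At each $\tilde t$, the two harmonics are separated by $\gtrsim\sqrt r/\hbar$ in position or by $\gtrsim(\hbar\sqrt r)^{-1}$ in frequency. The other factors are smooth in $\tilde z$ at scale $\sqrt r$, so the claim follows in this case.

For different centres, write $u_{c,p}$ as $e^{i\Phi}$ times an amplitude, where $\Phi=\arg u_0+(v_0\dot X_cX+\varphi)/\hbar$. The $j$-th derivatives of the amplitude are $O(\theta^j)$, and so are those of $\Phi$ for $j\geq2$. The vector $\nabla\arg u_0$ is orthogonal to $\nabla s$, and $\partial_s\Phi=\theta v_0\dot X_c$. Hence the slope $dy/dt$ in the direction $\nabla\Phi$ is $\theta\dot Y_c+O(\theta)$. Where the supports belonging to $c$ and $l$ meet, Lemma \ref{web} gives $|\dot Y_{cl}|\geq\hbar^{-2}$. The two phase gradients thus differ by $\gtrsim\theta\hbar^{-2}$,and repeated integration by parts proves the claim.
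\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
By Example \ref{beams} we may assume that $\alpha<3/4$. Take a smooth metric on $M$ which is Euclidean on an interior ball, and disjoint balls $B_j$ inside it. Let $\gamma_j\to0$. Choose $\theta_j$ so small that Proposition \ref{block} applies and that $\theta_j^{\gamma_j}$ is less than both $2^{-j}$ and the radius of $B_j$. Define $\lambda_j$ by
\[
\lambda_j^{-\alpha}=\theta_j^{3/2+\alpha-(C+1)\gamma_j},\qquad\text{so that}\qquad\theta_j^3=\lambda_j^{-\kappa(\alpha)+o(1)} .
\]
Shrink the $j$-th block by the factor $\lambda_j$. Its radius becomes $\lambda_j^{\kappa(\alpha)-1+o(1)}$, and its perturbation of the metric has $C^\alpha$ norm $O(\theta_j^{\gamma_j})$. Pack $B_j$ with disjoint copies of it. Doing this for all large $j$ produces a $C^\alpha$ metric on $M$.

The ball $B_j$ carries at least $\lambda_j^n\theta_j^{3+o(1)}$ quasimodes, and they satisfy the hypotheses of Lemma \ref{cluster} with $\lambda=\lambda_j$ and $\eta=\theta_j^{13/4}$. Therefore $|\cR(\lambda)|\geq\lambda^{n-\kappa(\alpha)-o(1)}$ at one of the two points $\lambda=\lambda_j\sqrt{1\pm\eta}$.
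\end{proof}

\section{Concluding remarks}\label{sec:remarks}

It was suggested in \cite{BNR} that the remainder might carry a weak notion of curvature. Theorem \ref{lower} shows an obstacle. Below $C^{3/4}$, the remainder can be dominated by waves trapped on short loops, and their contribution exceeds that of both the boundary and the curvature of any smooth metric.

Some questions are not settled here. Our upper bound loses a factor $\lambda^\epsilon$, and we have not tried to remove it for $\alpha>3/4$. For $n=3$ and $\alpha<1/2$, we show only that the optimal exponent lies between $3\alpha/2$ and $\kappa(\alpha)$. The gap comes from the opposite case of Proposition \ref{forcepath}, which describes reflection at the scale of the wavelength. This effect is stronger still on surfaces, which we have not treated. Finally, the proof needs a positive weight. For weights that change sign, as in \cite{BNR}, the size of the set where $\rho$ is small should enter the answer.

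\end{document}
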